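\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CY}{\mathcal{Y}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\sep}{\mathrm{sep}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\dpt}{dp}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}

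\title[Minimal $\gamma$--sheaves and extensions of Lie type]{Minimal $\gamma$--sheaves and the number of Galois extensions of Lie type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a global function field containing $\F_q$. We prove an asymptotic formula for the number of representations $\Gal_K\to\GL_n(\F_q)$ with large image, given determinant and given conductor. The conductor is the divisor along which the minimal $\gamma$--sheaf degenerates, and we do not average over it. The main term is an explicit product of local masses. We obtain a similar local--global formula for extensions with group $H(\F_q)$, for every split simply connected simple group $H$. The proof is a trace formula twisted by the absolute Frobenius.
\end{abstract}
\maketitle

\section{Introduction}

A $\gamma$--sheaf is a coherent sheaf $M$ with a map $\gamma\colon M\to\sigma^*M$ to its Frobenius pullback. Answering a question of Lyubeznik \cite{Lyu}, Blickle \cite{Bli} proved that on a regular $F$--finite scheme each $\gamma$--sheaf agrees, up to nilpotents, with a unique minimal one. Over a field, a $\gamma$--sheaf with bijective $\gamma$ is a Galois representation over $\F_q$. On a curve, minimal $\gamma$--sheaves therefore give canonical integral models of representations, much as rings of integers do for number fields. We use these models to count.

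The conjectures of Malle and Bhargava \cite{Bha} predict that the number of Galois extensions of a global field with a given group is governed by a product of local masses. Versions for heights on stacks, which allow wild ramification, are proposed in \cite{ESZB,DY}. Over function fields, asymptotics are known in degree at most $5$ \cite{BSW}. They are also known over $k(t)$ when $|k|$ is prime to the order of the group and large in terms of it \cite{LL}. In the wild case there are global results for abelian groups \cite{Lag,Gun}, and Gundlach and Seguin \cite{GS} prove an exact local--global principle for $p$--groups of class two. For some wild metacyclic groups there are local counts \cite{KM,TY}. We know of no published asymptotic for an infinite family of nonsolvable groups over one function field, nor of one for a nonsolvable group with individually prescribed ramification. This paper provides both.

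Let $K\supseteq\F_q$ be a global function field. A representation $\rho\colon\Gal_K\to\GL_n(\F_q)$ has a smallest $\gamma$--sheaf $M(\rho)$ of full rank. We call the divisor $\ff(\rho)=\sum e(\rho_x)\,x$ of $\det\gamma$ its \emph{conductor}. Here $e(\rho_x)/(q-1)$ is the $v$--function of the wild McKay correspondence \cite{WY}, and $\deg M(\rho)$ is the height of \cite{ESZB}. For a place $x$ with $N$ elements in its residue field, define $m_x(e)$ by
\begin{equation}\label{e.mass}
\sum_{e\ge0}m_x(e)u^e=\frac{1-u^{q-1}}{1-u}\prod_{i=1}^{n-1}\frac{1-N^iu^q}{1-N^iu}.
\end{equation}

\begin{thm}\label{t.A}
Let $n\geq 2$. Let $\ff=\sum e_xx$ be an effective divisor of degree $D$, and let $\chi\colon\Gal_K\to\F_q^\times$ be a character with $e(\chi_x)\equiv e_x \pmod{q-1}$ for all $x$. As $D\to\infty$, the number of homomorphisms $\rho\colon\Gal_K\to\GL_n(\F_q)$ with determinant $\chi$, conductor $\ff$ and image containing $\SL_n(\F_q)$ is
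\[
\bigl(1+O(e^{-cD/\log D})\bigr)\,|\SL_n(\F_q)|\prod_x m_x(e_x).
\]
The constants depend only on $K$, $n$ and $q$.
\end{thm}

The congruence on $\chi$ is necessary. The divisor $\ff$ is otherwise arbitrary: it may be a single prime, or a large multiple of a fixed point.

For other groups, a local homomorphism $\rho_x$ is described by an element $A\in H(K_x)$. A \emph{model of type} $\lambda$, for a dominant coweight $\lambda$, is a coset $gH(\CO_x)$ with $\sigma(g)^{-1}Ag\in H(\CO_x)\pi^\lambda H(\CO_x)$. Let $n_\lambda(\rho_x)$ be the number of such models, and let $d_x(\lambda)$ be the number of cosets of $H(\CO_x)$ in this double coset. Call $\lambda$ \emph{small} if its Euclidean length is less than $(q-1)/2$ times that of a short coroot.

\begin{thm}\label{t.B}
Let $H$ be a split, simply connected, almost simple group over $\F_q$, and let $2\varrho$ be the sum of its positive roots. Let $(\lambda_x)$ be dominant coweights, almost all zero, and put $D=\sum\langle2\varrho,\lambda_x\rangle\deg x$. As $D\to\infty$,
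\[
\sum_{\rho\colon\Gal_K\twoheadrightarrow H(\F_q)}\ \prod_x n_{\lambda_x}(\rho_x)
=\bigl(1+O(e^{-cD/\log D})\bigr)\,|H(\F_q)|\prod_x d_x(\lambda_x).
\]
If all $\lambda_x$ are small, then each $\rho_x$ has at most one model of small type, and the left side is the number of surjections of type $(\lambda_x)$.
\end{thm}

Both theorems hold with arbitrary local conditions at finitely many places (Theorem~\ref{t.C}).

The idea is that the models of all representations are the intersection points of a Hecke correspondence, on the stack of bundles, with the graph of $\sigma^*$. Away from the cusp we count these points by a spectral gap, as in the equidistribution of Hecke points \cite{COU}. In the cusp we bound the irreducible ones by an Eisenstein series. A sieve then isolates the minimal models.

The pattern of cutting off the cusp and sieving for maximality is that of Davenport--Heilbronn and Bhargava. The description of extensions by Lang's theorem is classical (see \cite{GS}). The lattice $M(\rho)$ is dual to the tuning module of \cite{WY} and to the maximal model of \cite{Gar}. Minimal roots were used as local ramification invariants in \cite{Mil}, and models of type $\lambda$ are the points of the varieties studied in \cite{Kis}. Section~\ref{s.local} contains the local theory, Section~\ref{s.trace} the global argument, and Section~\ref{s.app} some applications.

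\subsection*{Notation}
Let $X$ be a smooth, projective, geometrically connected curve over a field $k\supseteq\F_q$ with $r$ elements. Put $K=k(X)$, and let $\A$ and $\CO=\prod\CO_x$ be its adeles and integral adeles. At a place $x$ we have a uniformizer $\pi$, a residue field $\kappa$ with $N=N_x$ elements, and a fixed embedding $K^{\sep}\subset K_x^{\sep}$. Put $N(\ff)=r^{\deg\ff}$. The $q$th power map is $\sigma$.

Throughout, either $G=\GL_n$ and $H=\SL_n$ with $n\ge2$, or $G=H$ is as in Theorem~\ref{t.B}. We write $\det\colon G\to G/H$ for the quotient map, $G_a$ for its fiber over $a$, and $S=H(\F_q)$. Let $P=TU$ be a Borel subgroup of $G$. The \emph{type} $\lambda(B)$ of $B\in G(K_x)$ is the dominant coweight with $B\in G(\CO_x)\pi^{\lambda(B)}G(\CO_x)$. Put $|B|=N^{\langle2\varrho,\lambda(B)\rangle}$. Recall that
\[
N^{\langle2\varrho,\lambda\rangle}\le d_x(\lambda)\ll N^{\langle2\varrho,\lambda\rangle}.
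\]
We write $H(\pi^j)$ and $H(\fd)$ for principal congruence subgroups. Invariant measures on $G(K_x)$ and $G_b(K_x)$ give volume $1$ to cosets of $G(\CO_x)$ and $H(\CO_x)$, respectively.

The positive constants $c,C$ may change from line to line. They and all implied constants depend only on $K$, $G$, $q$, any fixed local conditions, and $\eps$ where it occurs. We freely use the divisor bound $\prod_x C(e_x+1)^C\ll N(\ff)^\eps$, where the product is over the support of $\ff=\sum e_xx$.

\section{Minimal $\gamma$--sheaves of Galois representations}\label{s.local}

\subsection{Twisted conjugacy}
Let $L$ be $K$ or $K_x$. The group $G(L)$ acts on itself by twisted conjugation, $A\mapsto\sigma(g)^{-1}Ag$. Given $A$, choose $v\in G(L^{\sep})$ with $\sigma(v)=Av$, and define $\rho_A\colon\Gal_L\to G(\F_q)$ by $s(v)=v\rho_A(s)$.

\begin{lem}\label{l.lang}
The map $A\mapsto\rho_A$ is a bijection from twisted conjugacy classes to conjugacy classes of homomorphisms, and it identifies stabilizers with centralizers.

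Let $y^{q-1}=a\in(G/H)(L)$, and let $\Gal_L$ act on $y$ by $\chi$. If we require $\det v=y$, the same holds for $H(L)$--orbits in $G_a(L)$ and $S$--conjugacy classes of homomorphisms with determinant $\chi$.
\end{lem}
\begin{proof}
By Lang's theorem, $v\mapsto\sigma(v)v^{-1}$ is a torsor under $G(\F_q)$. So the twisted classes correspond to the homomorphisms that become trivial in $H^1(L,G)$. This set is a point, by Hilbert 90 or by \cite{BT,Har2}. For the second statement, multiply $v$ on the left by an element of $G(L)$ to arrange $\det v=y$.
\end{proof}

The same argument over $\CO_x$ shows that $\rho$ is unramified if and only if it is represented by an element of $G(\CO_x)$.

\begin{lem}\label{l.orbit}
Let $B\in G(K_x)$, and let $s$ be the maximum of $\langle\alpha,\lambda(B)\rangle$ over the roots $\alpha$. The twisted $H(\CO_x)$--orbit of $B$ is invariant on both sides under $H(\pi^{2s+1})$. For measurable $\phi\ge0$,
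\begin{equation}\label{e.weyl}
\int_{G_b(K_x)}\phi=\sum_{[B]}\frac1{|Z_S(\rho_B)|}\int_{H(K_x)}\phi(\sigma(g)^{-1}Bg)\,dg,
\end{equation}
where $[B]$ runs over the twisted $H(K_x)$--orbits in $G_b(K_x)$ and $Z_S$ denotes the centralizer. The analogous formula holds for $G(K_x)$ acting on itself.
\end{lem}
\begin{proof}
Put $\theta(g)=B^{-1}\sigma(g)^{-1}Bg$ for $g\in H(\pi^{s+1})$. For $l>s$, the map $g\mapsto B^{-1}\sigma(g)B$ sends $H(\pi^l)$ into $H(\pi^{ql-s})\subseteq H(\pi^{l+1})$. Hence $\theta(g)^{-1}\theta(g')$ and $g^{-1}g'$ have the same congruence level. So $\theta$ permutes each finite quotient of $H(\pi^{s+1})$, and it is a measure preserving bijection of this group.

The orbit therefore contains $BH(\pi^{s+1})\supseteq H(\pi^{2s+1})B$, and the same holds at each of its points. Moreover the orbit map is locally a measure preserving homeomorphism, and its fibers are the cosets of the stabilizer. This gives \eqref{e.weyl}. The proof for $G$ is the same.
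\end{proof}

\begin{lem}\label{l.small}
Let $G=H$. Then $n_\lambda(\rho_x)$ is finite for each $\lambda$, and $\rho_x$ has at most one model of small type.
\end{lem}
\begin{proof}
Let $B'=\sigma(g)^{-1}Bg$. Then $\sigma(g)=BgB'^{-1}$ has type $q\lambda(g)$. The triangle inequality in the building gives
\[
(q-1)\|\lambda(g)\|\le\|\lambda(B)\|+\|\lambda(B')\|.
\]
This proves finiteness. If both types are small, then $\lambda(g)$ is shorter than every nonzero element of the coroot lattice. So $g\in H(\CO_x)$.
\end{proof}

\subsection{The conductor}
For the rest of this section let $G=\GL_n$. A matrix $A\in G(K_x)$ defines $\gamma\colon K_x^n\to\sigma^*K_x^n$. The lattice $g\CO_x^n$ is a $\gamma$--subsheaf if and only if $\sigma(g)^{-1}Ag$ is integral. Equivalently, its dual lattice of row vectors is stable under $\tau(\ell)=\sigma(\ell)A$.

Let $V$ be the space of columns $v$ over $K_x^{\sep}$ with $\sigma(v)=Av$. Then $\tau(\ell)v=(\ell v)^q$. So the rows $\ell$ for which all $\ell v$ are integral form a $\tau$--stable lattice. It contains every other $\tau$--stable lattice, since on such a lattice the powers $(\ell v)^{q^i}$ are bounded. Its dual is the smallest $\gamma$--subsheaf of full rank.

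\begin{defn}
The matrix $A$ is \emph{reduced} if $\CO_x^n$ is this smallest lattice. For a reduced $A$ we put $e(\rho_A)=\val\det A$.
\end{defn}

If a $\tau$--stable lattice $E$ has colength $m$ in the largest one, the determinant of $\tau$ on $E$ has valuation $e(E)=e(\rho)+(q-1)m$. Also $e(\rho)\equiv e(\det\rho)\pmod{q-1}$.

For a global $\rho$, the smallest lattices glue to a $\gamma$--sheaf $M(\rho)$ of degree $\deg\ff(\rho)/(q-1)$. Its structural map is injective. A nilpotent quotient of $M(\rho)$ is torsion, so its kernel has full rank and the quotient is zero. Thus $M(\rho)$ is minimal in the sense of \cite{Bli}.

\begin{lem}\label{l.red}
Let $A$ be integral and let $E$ be the lattice of integral rows.
\begin{enumerate}
\item[(a)] If $E'\supsetneq E$ is a minimal $\tau$--stable overlattice, then $\pi E'\subseteq E$. Whether $A$ is reduced depends only on $A\bmod\pi^q$.
\item[(b)] If $A\bmod\pi$ has corank $i$, then $E$ has $O(N^{\max(i-1,0)})$ maximal $\tau$--stable sublattices.
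\end{enumerate}
\end{lem}
\begin{proof}
(a) The lattice $E+\pi E'$ is $\tau$--stable and differs from $E'$, so it equals $E$. The stability of a lattice between $E$ and $\pi^{-1}E$ depends only on $A\bmod\pi^q$.

(b) By (a) we count the maximal submodules of $E/\pi E$. This module is the direct sum of a part where $\tau$ is nilpotent and a part where it is bijective, and every submodule splits accordingly. A maximal submodule is therefore of one of two kinds. It may be a hyperplane containing the image of $\tau$. Or it contains the nilpotent part, and then it is determined by a subspace of the $\F_q$--vector space attached to the bijective part.
\end{proof}

\subsection{The local masses}

\begin{prop}\label{p.mass}
Let $b\in K_x^\times$ have valuation $e\geq0$. The set of reduced matrices in $G_b(K_x)$ has measure $m_x(e)$. Moreover $m_x(e)=\sum|\Aut\rho|^{-1}$, summed over the local representations with $e(\rho)=e$.
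\end{prop}
\begin{proof}
Let $\psi$ be a character of $K_x^\times/K_x^{\times(q-1)}$ with $\psi(\pi)=1$, and put
\[
Z(\psi)=\sum_\rho\psi(\det A_\rho)\,u^{e(\rho)}/|\Aut\rho|.
\]
We show that $Z(1)$ is the series \eqref{e.mass} and that $Z(\psi)=0$ for $\psi\ne1$. Then the mass $m_x(e)$ is divided equally among the $q-1$ possible determinants, and \eqref{e.weyl} gives the first assertion.

For a finite dimensional $\kappa$--space $Y$ with a $q$--linear map $\tau$, define $\mu(Y)$ by $\mu(0)=1$ and $\sum_{Y'\subseteq Y}\mu(Y')=0$ for $Y\neq0$, the sum being over submodules. Then $\mu$ is multiplicative for the decomposition into nilpotent and bijective parts. For nilpotent $Y$ of dimension $i$, it equals $(-1)^iN^{i(i-1)/2}$ if $\tau=0$, and it vanishes otherwise.

Let $s_j$ be the average of $\mu(\kappa^j,\theta)\psi(\det\theta)$ over $\theta\in\GL_j(\kappa)$, and let $t_j$ be the average of $\psi(\det\theta)$. Average the defining relation against $\psi(\det\theta)$. Counting block triangular matrices gives $\sum_{j=0}^ms_jt_{m-j}=0$ for $m\ge1$. Hence $(s_j)=(1,-1,0,0,\dots)$ if $\psi=1$, and $(s_j)=(1,0,0,\dots)$ otherwise.

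By Lemma~\ref{l.red}(a),
\[
u^{e(\rho)}=\sum\mu(E'/E)\,u^{e(E)},
\]
summed over pairs of $\tau$--stable lattices with $\pi E'\subseteq E\subseteq E'$. Indeed, the sum over $E'$ vanishes unless $E$ is the largest lattice. Summing over $E$ first and using Lemma~\ref{l.orbit}, we get
\[
Z(\psi)=\int_{M_n(\CO_x)}\psi(\det A)\,u^{\val\det A}\sum_Y\mu(Y)\,u^{(q-1)\dim Y}\,dA.
\]
Here $Y$ runs over the quotients of the row space $(\kappa^n,\tau)$, and $dA$ is Haar measure on $G(K_x)$.

A quotient with $\mu(Y)\neq0$ is given by two independent subspaces of the column space, of dimensions $j$ and $i$. They are dual to the bijective part of $Y$ and to the part where $\tau=0$. There are $\binom nj_N\binom{n-j}i_NN^{ij}$ such pairs, in terms of Gaussian binomials. Twisted conjugation by $G(\CO_x)$ makes them coordinate subspaces. The condition on $A\bmod\pi$ is then that the first $j$ columns are $\binom\theta0$ with $\theta\in\GL_j(\kappa)$, and that the next $i$ columns vanish.

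Dividing these $i$ columns by $\pi$ removes their condition and contributes $u^i$. For the first $j$ columns, pass to the Schur complement, which is uniformly distributed in $M_{n-j}(\CO_x)$ for the additive measure. After summing over $\theta$ and the $\binom nj_N$ subspaces, the remaining integral is $s_jJ_{n-j}(N^ju)$, where
\[
J_m(u)=\int_{M_m(\CO_x)}\psi(\det A)\,u^{\val\det A}\,dA
\]
for Haar measure on $\GL_m(K_x)$. Counting sublattices gives $J_m(u)=\prod_{l=0}^{m-1}(1-N^lu)^{-1}$ for $\psi=1$. For $\psi\neq1$ and $m\ge1$ we have $J_m=0$. The $q$--binomial theorem evaluates the sum over $i$, and
\[
Z(\psi)=\sum_{j=0}^n s_j\,u^{(q-1)j}J_{n-j}(N^ju)\prod_{l=j}^{n-1}(1-N^lu^q).
\]
This is $0$ for $\psi\ne1$. For $\psi=1$ the terms $j=0,1$ add up to \eqref{e.mass}.
\end{proof}

All factors in \eqref{e.mass} have nonnegative coefficients. The integral matrices in $G_b(K_x)$ have measure equal to the number of sublattices of colength $e$. Therefore, uniformly in $e$ and $x$,
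\begin{equation}\label{e.size}
(1-N^{-1})N^{(n-1)e}\le m_x(e)\le\operatorname{vol}\bigl(M_n(\CO_x)\cap G_b\bigr)\le(1+C/N)N^{(n-1)e}.
\end{equation}

\section{A trace formula twisted by Frobenius}\label{s.trace}

We return to general $G$. Fix $\chi$, $a$ and $y$ over $K$ as in Lemma~\ref{l.lang}. Fix $z\in(G/H)(\A)$, and put $b=az^{1-q}$ and $\CY=G_z(\A)$. All estimates will be uniform in these choices, which are trivial if $G=H$.

\begin{defn}
A \emph{test function} is a product $f=\prod f_x$ of functions $f_x\colon G_{b_x}(K_x)\to[0,1]$, together with integers $j_x\ge0$ and powers $Q_x\geq1$ of $N_x$, such that:
\begin{enumerate}
\item[(a)] $f_x$ is invariant under twisted conjugation by $H(\CO_x)$ and on both sides under $H(\pi^{j_x})$, and it is supported where $|B|\le Q_x$;
\item[(b)] almost all $x$ are \emph{good}, meaning $j_x=0$ and $Q_x=1$; at good places $b_x$ is a unit and $f_x$ is the characteristic function of $G_{b_x}(\CO_x)$.
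\end{enumerate}
Its \emph{size} is $Q=\prod Q_x$ and its \emph{level} is $\fd=\sum j_xx$.
\end{defn}

For $\rho=\rho_A$ with $A\in G_a(K)$, put $O_x(\rho)=\sum_gf_x(\sigma(g)^{-1}Ag)$, summed over $g\in G_{z_x}(K_x)/H(\CO_x)$. Call $\rho$ and $A$ \emph{large} if the image of $\rho$ contains $S$. Unfolding with Lemma~\ref{l.lang} gives
\begin{equation}\label{e.I}
I(f):=\frac1{|S|}\sum_{\substack{\rho\text{ large}\\ \det\rho=\chi}}\prod_xO_x(\rho)
=\int_{H(K)\backslash\CY}\ \sum_{\substack{A\in G_a(K)\\ \text{large}}}f(\sigma(g)^{-1}Ag)\,dg .
\end{equation}
Our aim is to show that $I(f)$ is close to $\int f$.

\subsection{The cusp}
Let $\delta$ be the modulus character of $P(\A)$, extended to $G(\A)$ by right $G(\CO)$--invariance. Let $\varpi$ be a uniformizer at one fixed place.

By reduction theory \cite{Har1}, each class in $G(K)\backslash G(\A)/G(\CO)$ has a representative $\bar g=ut$ of the following form. The element $u$ lies in a fixed compact set $\omega\subset U(\A)$ with $U(K)\omega=U(\A)$. The element $t$ lies in a fixed compact subset of $T(\A)$ times some $\varpi^\nu$, and $|\alpha(t)|\ge c$ for all simple roots $\alpha$. The sets $t^{-1}\omega t$ then lie in one compact set.

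Choose such representatives, and define the \emph{depth} $\dpt(g)$ as the maximum of $1$ and the $|\alpha(t)|$, for $\alpha$ simple. Then $\dpt(g)\ll\delta(\bar g)\ll\dpt(g)^C$. Put $\Aut g=G(K)\cap gG(\CO)g^{-1}$. Bounding the poles of matrix entries shows that $\Aut g$ and $\Aut\sigma(g)$ have order $O(\dpt(g)^C)$.

The set $U(K)\backslash U(\A)tG(\CO)$ has volume $O(\delta(t)^{-1})$. Once $\deg\det g$ is fixed, only $O((1+\log R)^C)$ coweights $\nu$ give depth at most $R$. So for small $\eps>0$ and $R\geq1$,
\begin{equation}\label{e.vol}
\sum_{\dpt(g)\ge R}\frac{\delta(\bar g)^{1+\eps}}{\dpt(g)\,|\Aut g|}\ll R^{-1/2},
\end{equation}
summed over the classes with a fixed value of $\deg\det g$. The part of $H(K)\backslash\CY$ lying over the class of $g$ has volume at most $(r-1)/|\Aut g|$. In particular, the part of depth at least $R$ has volume $O(R^{-1/2})$.

Call $A\in G(K)$ \emph{irreducible} if no twisted conjugate of it lies in a proper standard parabolic subgroup. By Lang's theorem for parabolic subgroups, large elements are irreducible.

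\begin{prop}\label{p.cusp}
Let $F\ge0$ be a compactly supported function on $G(\A)$, invariant on both sides under $G(\CO)$. Suppose that $\deg\det B$ is constant and $\prod|B_x|\le Q$ on its support. Then for $R\ge1$,
\[
\sum_{\dpt(g)\ge R}\frac1{|\Aut g|}\sum_{\substack{A\in G(K)\\ \mathrm{irreducible}}}F(\sigma(g)^{-1}Ag)\ll Q^\eps R^{-1/2}\int F.
\]
\end{prop}
\begin{proof}
Only one value of $\deg\det g$ contributes. Take $g=ut$ to be a chosen representative, and put $h=\sigma(g)=\sigma(u)t^q$. Write $A=u_0t_0\xi$ with $u_0\in U(K)$, $t_0\in T(K)$ and $\xi$ running through representatives of $P(K)\backslash G(K)$. Fix $\xi$, and write $\xi g\in t'U(\A)G(\CO)$ with $t'\in T(\A)$.

There is a compact open subgroup $U'\subset U(\A)$, independent of $g$, with $h^{-1}U'h\subseteq U(\CO)$. The summand, as a function of $u_0\in U(\A)$, is left $U'$--invariant. So the sum over $U(K)$ is bounded by a constant times the integral over $U(\A)$:
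\[
\sum_{u_0}F(h^{-1}u_0t_0\xi g)\ll\delta(\xi g)\int_{U(\A)}F(t^{-q}t_0t'u_1)\,du_1 .
\]
The map $T(K)\to T(\A)/T(\CO)$ has kernel $T(k)$. By the Iwasawa decomposition, the sum over $t_0$ is therefore $O(\delta(\xi g)\int F)$. A nonzero term requires $\delta(t^{-q}t')\ge Q^{-1}$, and hence $\delta(\xi g)\gg Q^{-1}$. So we may replace $\delta(\xi g)$ by $Q^\eps\delta(\xi g)^{1+\eps}$.

For $w$ in the Weyl group, let $E_w(g)$ be the sum of $\delta(\xi g)^{1+\eps}$ over the $\xi$ in the Bruhat cell of $w$. Since $t^{-1}\omega t$ is bounded, $E_w(u't)\asymp E_w(ut)$ for all $u'\in\omega$. So $E_w(g)$ is bounded by a constant times its average over $U(K)\backslash U(\A)$. By the constant term formula for Eisenstein series in the range of absolute convergence \cite[II.1.6--7]{MW}, this average is
\[
c_w(\eps)\,\delta(t)^{1+\eps}\prod_{\beta>0,\ w\beta<0}|\beta(t)|^{-1-2\eps},\qquad c_w(\eps)<\infty .
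\]
If $A$ is irreducible, then $w$ lies in no proper standard parabolic subgroup. Every simple root therefore occurs in some $\beta$ in the product, and the product is $O(\dpt(g)^{-1})$. Now apply \eqref{e.vol}.
\end{proof}

\subsection{Equidistribution}
Let $L^2_0$ be the space of functions of integral zero in $L^2(H(K)\backslash H(\A))$. In rank at least two, the next lemma is a form of Howe's argument (compare \cite{HT}). We give the proof because we need uniformity in $x$ and all characteristics.

\begin{lem}\label{l.decay}
Let $g_1,g_2\in G(K_x)$, and let $v_i\in L^2_0$ be a unit vector fixed by $g_iH(\pi^j)g_i^{-1}$. Then $|\langle v_1,v_2\rangle|\ll N^{Cj}\,|g_1^{-1}g_2|^{-c}$.
\end{lem}
\begin{proof}
We may assume $g_2=g_1\pi^\lambda$, where $\lambda$ is any Weyl conjugate of the type of $g_1^{-1}g_2$.

\emph{Rank at least two.} Twisting the representation of $H(K_x)$ by conjugation with $g_1$, we may assume $g_1=1$. If $H\ne\mathrm{Sp}_4$, choose roots $\alpha,\beta$ forming a basis of a subsystem of type $A_2$, and put $W=U_\beta U_{\alpha+\beta}$ and $m=1$. If $H=\mathrm{Sp}_4$, let $W$ be the unipotent radical of the Siegel parabolic, let $\alpha$ be a root of its Levi subgroup, and put $m=2$.

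In both cases $W(K_x)$ is abelian, and its dual is the space of binary forms $\phi(X_1,X_2)$ of degree $m$. With suitable coordinates, $u_\alpha(s)$ acts by $X_1\mapsto X_1+sX_2$, and $u_{-\alpha}(s)$ acts by $X_2\mapsto X_2+sX_1$. The Weyl orbit of $\alpha$ spans the root space. So we can choose $\lambda$ such that $l=\langle\alpha,\lambda\rangle$ satisfies $N^l\ge|g_2|^c$.

By strong approximation \cite{Pra}, $L^2_0$ has no nonzero $H(K_x)$--invariant vector. By the Howe--Moore theorem \cite{HM}, it has no nonzero $W(K_x)$--invariant vector either. So the spectral measure $\Pi$ of $W(K_x)$ is carried by the nonzero forms. Let $\Omega$ be the set of nonzero forms with
\[
|\phi(0,1)|\le N^{-ml/2}\,|\phi(1,0)|.
\]
For a fixed $\phi\neq0$, consider the $s$ for which the translate of $\phi$ by $u_\alpha(s)$ lies in $\Omega$. They lie within distance $N^{-l/2}$ of a root of $\phi(s,1)$, so they have measure at most $2N^{-l/2}$. The vector $v_1$ is fixed by $u_\alpha(\pi^j\CO_x)$. Averaging over this group gives $\|\Pi(\Omega)v_1\|^2\le2N^{j-l/2}$.

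Outside $\Omega$ we have $|\phi(1,0)|\le N^{ml/2}|\phi(0,1)|$, and $v_2$ is fixed by $u_{-\alpha}(\pi^{j-l}\CO_x)$. The same argument gives $\|(1-\Pi(\Omega))v_2\|^2\le2N^{j-l/2}$. Hence $|\langle v_1,v_2\rangle|\le3N^{j/2-l/4}$.

\emph{Rank one.} Here $H=\SL_2$. In $L^2(\GL_2(K)\backslash\GL_2(\A)/\varpi^{\mathbb Z})$, the orthogonal complement of the functions of the determinant is a tempered representation of $\GL_2(K_x)$. For cusp forms this is the Ramanujan conjecture \cite{Dri}, \cite[Th\'eor\`eme VI.10]{Laf}. The rest of the complement is unitarily induced from characters \cite{MW}. Put $l=|\lambda_1-\lambda_2|$. By \cite{CHH}, unit vectors in this complement fixed by the groups $g_i\GL_2(\pi^j)g_i^{-1}$ have inner product at most $N^{4j}(l+1)N^{-l/2}$.

To transfer this to $\SL_2$, choose a compact open subgroup $\Lambda=\prod\Lambda_{x'}$ of $\A^\times$ with $\Lambda\cap K^\times=1$, whose factor at $x$ is the group of units congruent to $1$ modulo $\pi^j$. Let $\iota(t)$ be $\operatorname{diag}(t,1)$, conjugated by $g_1$ at $x$. Put $\tilde v_i(s\,\iota(t))=v_i(s)$ for $s\in H(\A)$ and $t\in\Lambda$. Extend $\tilde v_i$ invariantly under $\GL_2(K)\varpi^{\mathbb Z}$, and by zero elsewhere. Taking determinants shows that this is well defined. The extension multiplies inner products by a constant, lands in the complement above, and $\tilde v_i$ is fixed by $g_i\GL_2(\pi^j)g_i^{-1}$.
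\end{proof}

Let $I_R(f)$ be the integral in \eqref{e.I}, taken over $\dpt(g)\le R$ and with the sum over \emph{all} $A\in G_a(K)$.

\begin{prop}\label{p.equi}
For a test function of size $Q$ and level $\fd$,
\[
I_R(f)=\int f+O\bigl(Q^{1+\eps}R^{-1/2}+Q^{1-c}(RN(\fd))^C\bigr).
\]
\end{prop}
\begin{proof}
Fix $A_0\in G_a(K)$, and fix $g_1,g_2\in G(\A)$ with determinants $z^q/a$ and $z$. For $g\in\CY$, write $\sigma(g)=A_0s_1g_1$ and $g=s_2g_2$ with $s_i\in H(\A)$. Put $\phi(s)=f(g_1^{-1}sg_2)$. Then
\[
\sum_{A\in G_a(K)}f(\sigma(g)^{-1}Ag)=\sum_{\xi\in H(K)}\phi(s_1^{-1}\xi s_2).
\]
The right side is the kernel of the operator $\mathcal R(\phi)$ by which $\phi$ acts on $L^2(H(K)\backslash H(\A))$.

The function $\phi$ is left invariant under $U_1$ and right invariant under $U_2$, where $U_i=g_iH(\fd)g_i^{-1}$. So the kernel equals $\langle\mathcal R(\phi)\epsilon_2,\epsilon_1\rangle$, where $\epsilon_i$ is the characteristic function of the image of $s_iU_i$, scaled to have integral $1$. The bounds on $\Aut g$ and $\Aut\sigma(g)$ give $\|\epsilon_i\|\ll(RN(\fd))^C$ when $\dpt(g)\leq R$.

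On $L^2_0$, the norm of $\mathcal R(\phi)$ is at most the product of the norms of the $\mathcal R(\phi_x)$. These are at most $1$ at good places. At any other place, Lemma~\ref{l.decay} bounds the norm by
\[
CN^{Cj_x}\int_{|B|\le Q_x}|B|^{-c}\,dB\ll N^{Cj_x}(1+\log_NQ_x)^C\,Q_x^{1-c}.
\]
By the divisor bound, the product is $O(N(\fd)^CQ^{1-c})$. The constant functions contribute $\int f/\operatorname{vol}(H(K)\backslash H(\A))$ to the kernel. Now integrate over $\dpt(g)\le R$, using $\int f\ll Q^{1+\eps}N(\fd)^\eps$ and the volume bound after \eqref{e.vol}. Since $f_x\leq1$ and $\{|B|\leq 1\}$ has measure at most $1$, places with $Q_x=1$ do not enter the bound for $\int f$, so in fact $\int f\ll Q^{1+\eps}$.
\end{proof}

\subsection{The local--global formula}

\begin{thm}\label{t.trace}
There is $\eta>0$ with the following property. If $f$ is a test function with $N(\fd)\le Q^\eta$, and $D=\log Q$ is large, then
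\[
I(f)=\bigl(1+O(e^{-cD/\log D})\bigr)\int f+O(Q^{1-c}).
\]
\end{thm}
\begin{proof}
Put $R=Q^\eta$. For small $\eta$, Proposition~\ref{p.equi} gives $I_R(f')=\int f'+O(Q^{1-c})$ for all test functions $f'$ of size $Q$ whose level has norm at most $Q^{2\eta}$. Apply Proposition~\ref{p.cusp} to the characteristic function of the set where $|B_x|\le Q_x$ and $\val\det B_x=\val b_x$ for all $x$. It shows that depth greater than $R$ contributes $O(Q^{1-c})$ to $I(f)$. It remains to bound the contribution to $I_R(f)$ of the $A$ that are not large.

The places that are not good have total degree $O(D)$, and $\chi$ is tame and unramified elsewhere. So the cover of $X$ defined by $\chi$ has genus $O(D)$. Choose a multiple $\ell$ of $q-1$ with $r^\ell\asymp D^4$. By the Weil bound for this cover, at least $D$ good places of degree $\ell$ split completely in it. Choose $m\gg D/\log D$ of them whose sum has norm at most $Q^\eta$.

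Let $S'$ be a proper subgroup of $S$. By Jordan's lemma, some conjugacy class of $S$ does not meet $S'$. At each chosen place, take $B_x\in G_{b_x}(\CO_x)$ whose Frobenius lies in this class. By Lemma~\ref{l.orbit}, its twisted $H(\CO_x)$--orbit is invariant under $H(\pi)$ and has measure at least $1/|S|$. Let $f'$ be obtained from $f$ by removing these $m$ orbits from the support.

Suppose that the image of $\rho_A$ meets $S$ in $S'$. Then Frobenius at each chosen place lies in $S'$, so $A$ contributes equally to $I_R(f)$ and $I_R(f')$. All such $A$ together contribute at most
\[
I_R(f')\le(1-1/|S|)^m\int f+O(Q^{1-c}).
\]
Summing over the finitely many $S'$ finishes the proof.
\end{proof}

We now prove Theorems~\ref{t.A} and~\ref{t.B}, in the following stronger form.

\begin{thm}\label{t.C}
Fix a finite set $\Sigma$ of places and homomorphisms $\rho^0_x\colon\Gal_{K_x}\to G(\F_q)$ for $x\in\Sigma$. Theorems~\ref{t.A} and~\ref{t.B} remain true if we count only those $\rho$ for which $\rho_x$ is $S$--conjugate to $\rho_x^0$ for all $x\in\Sigma$, and replace the local factors at $x\in\Sigma$ by $|Z_S(\rho^0_x)|^{-1}$.

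In Theorem~\ref{t.A} we assume $\det\rho^0_x=\chi_x$ and $e(\rho^0_x)=e_x$. In Theorem~\ref{t.B} the coweights and the weights $n_{\lambda_x}$ at $\Sigma$ are omitted.
\end{thm}
\begin{proof}
For $\GL_n$, choose $z$ such that $\val b_x=e_x$ for all $x$. This is possible by the congruence on $\chi$.

For $x\in\Sigma$, let $f_x$ be the characteristic function of the twisted $H(\CO_x)$--orbit of an element representing $\rho^0_x$. We take this element reduced if $G=\GL_n$, and fixed once and for all if $G=H$. By Lemma~\ref{l.orbit}, $j_x$ and $Q_x$ are bounded. The function $O_x$ is a positive constant on the class of $\rho_x^0$ and is zero elsewhere. By \eqref{e.weyl}, $\int f_x$ is this constant divided by $|Z_S(\rho^0_x)|$.

\emph{The case $G=H$.} For $x\notin\Sigma$, let $f_x$ be the characteristic function of the double coset of $\pi^{\lambda_x}$. Then $O_x=n_{\lambda_x}$ and $\int f_x=d_x(\lambda_x)$. Since $\int f\gg Q\asymp r^D$, the claim follows from Theorem~\ref{t.trace} and Lemma~\ref{l.small}.

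\emph{The case $G=\GL_n$.} For $x\notin\Sigma$, let $f_x$ be the characteristic function of the reduced matrices. Then $O_x(\rho)$ is $1$ if $e(\rho_x)=e_x$ and $0$ otherwise, and $\int f_x=m_x(e_x)$. We take $Q=N(\ff)^{n-1}$. The level of $f$ is too large for Theorem~\ref{t.trace}, so we sieve.

Let $\fa\le\ff$ be a reduced divisor prime to $\Sigma$. Let $f^\fa$ agree with $f$ at $\Sigma$. At the places of $\fa$ let it be the characteristic function of the integral matrices that are not reduced, and at the other places that of all integral matrices. Then $f=\sum_\fa\mu(\fa)f^\fa$, where $\mu$ is now the usual M\"obius function. By Lemma~\ref{l.red}(a), $f^\fa$ has level $q\fa$ plus a bounded divisor.

Since $\sum_{x\mid\ff}N_x^{-1}\ll\log D$, the bounds \eqref{e.size} give
\begin{equation}\label{e.sieve}
\int f\gg QD^{-C},\qquad\sum_\fa\int f^\fa\ll QD^C,\qquad\int f^\fa\ll Q^{1+\eps}N(\fa)^{-1}.
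\end{equation}
We claim that also
\begin{equation}\label{e.tail}
I(f^\fa)\ll Q^{1+\eps}N(\fa)^{-1}.
\end{equation}

Automorphism groups of generically bijective $\gamma$--sheaves of rank $n$ embed in $\GL_n(\F_q)$. So $I(f^\fa)$ is at most a constant times the number of isomorphism classes of the following objects: irreducible locally free $\gamma$--sheaves $M$, with $\det\gamma$ of divisor $\ff$, which are not reduced at any place of $\fa$.

For each such $M$, pass at every place of $\fa$ to a minimal stable overlattice of the dual. This gives a $\gamma$--subsheaf $M'$ whose divisor $\ff'=\sum e'_xx$ satisfies $\ff'\le\ff-(q-1)\fa$. By Lemma~\ref{l.red}(b), a given $M'$ arises from $O(Q^\eps w(M'))$ sheaves $M$. Here $w=\prod_xN_x^{\max(i_x-1,0)}$, and $i_x$ is the corank of $\gamma$ at $x$.

An integral matrix of type $\lambda$ with $\sum\lambda_i=e'$ and corank $i$ satisfies
\[
\langle2\varrho,\lambda\rangle\le(n-1)e'-2(e'-\lambda_1),\qquad i-1\le e'-\lambda_1.
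\]
So the integral of $w$ over the integral adelic matrices with divisor $\ff'$ is $O(N(\ff')^{n-1+\eps})$. Proposition~\ref{p.cusp} with $R=1$ now gives
\[
\sum_{M'}w(M')\ll N(\ff')^{n-1+\eps}\ll Q^{1+\eps}N(\fa)^{-1}.
\]
There are $O(Q^\eps)$ choices of $\ff'$, which proves \eqref{e.tail}.

There are also $O(Q^\eps)$ choices of $\fa$. For $N(\fa)\le Q^{\eta/2q}$, apply Theorem~\ref{t.trace} to $f^\fa$. For larger $\fa$, both $I(f^\fa)$ and $\int f^\fa$ are $O(Q^{1-c})$, by \eqref{e.sieve} and \eqref{e.tail}. Summing over $\fa$ and using \eqref{e.sieve}, we obtain $I(f)=(1+O(e^{-cD/\log D}))\int f$.
\end{proof}

\section{Applications and Examples}\label{s.app}

\subsection{Counting by height}
Summing Theorem~\ref{t.A} over the conductors gives an asymptotic of Malle type for each group between $\SL_n(\F_q)$ and $\GL_n(\F_q)$. Let $\zeta$ be the zeta function of $X$, let $g_X$ be its genus, and put $\beta=|\Pic^0(X)|\,r^{1-g_X}/(r-1)$.

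\begin{cor}
Let $st=q-1$, and let $\Gamma\subseteq\GL_n(\F_q)$ be the subgroup defined by $\det^t=1$. As $h\to\infty$, the number of surjections $\rho\colon\Gal_K\to\Gamma$ with $\deg M(\rho)=h$ is asymptotic to
\[
|\Gamma|\,\beta\,\mathfrak S\;r^{((n-1)(q-1)+t)h},\qquad
\mathfrak S=\prod_x\Bigl(1-\frac1{N_x}\Bigr)\sum_{j\ge0}\frac{m_x(sj)}{N_x^{j(s(n-1)+1)}}>0.
\]
For $\Gamma=\GL_n(\F_q)$ we have $\mathfrak S=\prod_{i=2}^n\zeta(i)\big/\prod_{i=1}^n\zeta(nq-i)$.
\end{cor}
\begin{proof}
A character with $\chi^t=1$ satisfies the congruence of Theorem~\ref{t.A} only if $\ff=s\fa$, and then $\deg\fa=th$. By Kummer theory, the number of such $\chi$ is $\sum_\omega\omega(\fa)$, summed over the complex characters of $\Pic(X)$ with $\omega^t=1$.

Put $w=s(n-1)$. By \eqref{e.size}, the series $\sum_\fa\omega(\fa)u^{\deg\fa}\prod_xm_x(s\,a_x)$, where $\fa=\sum a_xx$, is $L(\omega,r^wu)$ times an Euler product that converges absolutely for $|u|<r^{-w-1/2}$. The $L$--function is a polynomial unless $\omega$ factors through the degree. Each of the $t$ characters that do so contributes $(1+o(1))\beta\mathfrak S\,r^{(w+1)th}$ in degree $th$. Now use $|\Gamma|=t\,|\SL_n(\F_q)|$.

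Characters $\chi$ of order less than $t$ give a smaller exponent, so they do not affect the asymptotic. The last formula follows from \eqref{e.mass}.
\end{proof}

\subsection{Extensions with prescribed local behavior}
Nori \cite{Nor} realized the groups $H(\F_q)$ by \'etale covers of the affine line. We obtain an arithmetic version over every $K$, with local conditions.

\begin{cor}
Let $H$ be as in Theorem~\ref{t.B}, with $q$ arbitrary. Let $\Sigma$ be a finite set of places, let $\infty\notin\Sigma$ be a further place, and let $\rho_x^0\colon\Gal_{K_x}\to H(\F_q)$ be given for $x\in\Sigma$. Then there is a surjection $\Gal_K\to H(\F_q)$ which is unramified outside $\Sigma\cup\{\infty\}$ and is conjugate to $\rho^0_x$ at each $x\in\Sigma$.
\end{cor}
\begin{proof}
Apply Theorem~\ref{t.C} with $\lambda_\infty$ large and all other $\lambda_x$ zero. The sum is then positive, and a model of type $0$ is unramified.
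\end{proof}

\subsection{Cubic extensions in characteristic two}
The smallest case can be compared with familiar predictions.

\begin{ex}
Let $n=q=2$, so that $\GL_2(\F_2)=S_3$. The permutation representation is the sum of the standard one and the trivial one. By \cite{WY}, $2\ff(\rho)$ is therefore the discriminant of the associated cubic extension. Formula \eqref{e.mass} gives $m_x(1)=N$ and $m_x(e)=N^e-N^{e-1}$ for $e\geq2$. Theorem~\ref{t.A} says that the number of non-Galois cubic extensions with the \emph{given} discriminant $2\ff$ is asymptotic to $\prod m_x(e_x)$. In the count by height, $\mathfrak S$ is the Davenport--Heilbronn constant $1/\zeta(3)$.

Take $K=k(t)$ and $\ff=e\cdot\infty$. The quadratic resolvents are the $2(r-1)r^{e-1}$ extensions $y^2+y=g(t)$ with $g$ of degree $2e-1$. By class field theory, one with Jacobian $J$ belongs to $(|J(k)[3]|-1)/2$ cubic extensions. So the average of $|J(k)[3]|$ over this family tends to $2$, as the Cohen--Lenstra heuristics predict.
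\end{ex}

\begin{rem}
In general $\ff(\rho)$ is neither the discriminant nor the Artin conductor, and we make no claim about those orderings. For $H$ other than $\SL_n$, Theorem~\ref{t.B} is an unweighted count only for small types. Nonzero small types exist for every $H$ when $q\ge4$. For the other types it counts extensions together with their models.
\end{rem}

\begin{thebibliography}{ESZB}
\bibitem[Bha]{Bha} M. Bhargava, \emph{Mass formulae for extensions of local fields, and conjectures on the density of number field discriminants}, IMRN (2007).
\bibitem[BSW]{BSW} M. Bhargava, A. Shankar, X. Wang, \emph{Geometry-of-numbers methods over global fields I}, arXiv:1512.03035.
\bibitem[Bli]{Bli} M. Blickle, \emph{Minimal $\gamma$--sheaves}, Algebra Number Theory 2 (2008).
\bibitem[BT]{BT} F. Bruhat, J. Tits, \emph{Groupes alg\'ebriques sur un corps local III}, J. Fac. Sci. Univ. Tokyo 34 (1987).
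\bibitem[COU]{COU} L. Clozel, H. Oh, E. Ullmo, \emph{Hecke operators and equidistribution of Hecke points}, Invent. Math. 144 (2001).
\bibitem[CHH]{CHH} M. Cowling, U. Haagerup, R. Howe, \emph{Almost $L^2$ matrix coefficients}, J. Reine Angew. Math. 387 (1988).
\bibitem[DY]{DY} R. Darda, T. Yasuda, \emph{The Batyrev--Manin conjecture for DM stacks II}, preprint (2025).
\bibitem[Dri]{Dri} V. Drinfeld, \emph{Proof of the Petersson conjecture for $\GL(2)$ over a global field of characteristic $p$}, Funct. Anal. Appl. 22 (1988).
\bibitem[ESZB]{ESZB} J. Ellenberg, M. Satriano, D. Zureick-Brown, \emph{Heights on stacks and a generalized Batyrev--Manin--Malle conjecture}, arXiv:2106.11340.
\bibitem[Gar]{Gar} F. Gardeyn, \emph{The structure of analytic $\tau$--sheaves}, J. Number Theory 100 (2003).
\bibitem[Gun]{Gun} F. Gundlach, \emph{Multivariate counting of wild abelian extensions}, arXiv:2607.27364.
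\bibitem[GS]{GS} F. Gundlach, B. Seguin, \emph{Counting two-step nilpotent wildly ramified extensions of function fields}, arXiv:2502.18207.
\bibitem[Har1]{Har1} G. Harder, \emph{Minkowskische Reduktionstheorie \"uber Funktionenk\"orpern}, Invent. Math. 7 (1969).
\bibitem[Har2]{Har2} G. Harder, \emph{\"Uber die Galoiskohomologie halbeinfacher algebraischer Gruppen III}, J. Reine Angew. Math. 274/275 (1975).
\bibitem[HM]{HM} R. Howe, C. Moore, \emph{Asymptotic properties of unitary representations}, J. Funct. Anal. 32 (1979).
\bibitem[HT]{HT} R. Howe, E.-C. Tan, \emph{Non-abelian harmonic analysis}, Springer, 1992.
\bibitem[Kis]{Kis} M. Kisin, \emph{Moduli of finite flat group schemes, and modularity}, Ann. of Math. 170 (2009).
\bibitem[KM]{KM} J. Kl\"uners, R. M\"uller, \emph{Counting Frobenius extensions over local function fields}, arXiv:2604.02152.
\bibitem[Laf]{Laf} L. Lafforgue, \emph{Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. 147 (2002).
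\bibitem[Lag]{Lag} T. Lagemann, \emph{Distribution of Artin--Schreier extensions}, arXiv:1107.0906.
\bibitem[LL]{LL} A. Landesman, I. Levy, \emph{Homological stability for Hurwitz spaces and applications}, preprint (2025).
\bibitem[Lyu]{Lyu} G. Lyubeznik, \emph{$F$--modules: applications to local cohomology and $D$--modules in characteristic $p>0$}, J. Reine Angew. Math. 491 (1997).
\bibitem[Mil]{Mil} C. Miller, \emph{Equicharacteristic \'etale cohomology in dimension one}, arXiv:0906.4093.
\bibitem[MW]{MW} C. M\oe glin, J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge Univ. Press, 1995.
\bibitem[Nor]{Nor} M. Nori, \emph{Unramified coverings of the affine line in positive characteristic}, in: Algebraic geometry and its applications, Springer, 1994.
\bibitem[Pra]{Pra} G. Prasad, \emph{Strong approximation for semi-simple groups over function fields}, Ann. of Math. 105 (1977).
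\bibitem[TY]{TY} J. Tavernier, T. Yasuda, \emph{The McKay correspondence and local heights for wild-by-tame split metacyclic groups}, arXiv:2605.04697.
\bibitem[WY]{WY} M. M. Wood, T. Yasuda, \emph{Mass formulas for local Galois representations and quotient singularities I}, IMRN (2015).
\end{thebibliography}

\end{document}
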